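\documentclass[a4paper, 11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, stmaryrd, hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{setup}[thm]{Setup}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}

\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\FF{\mathbb{F}}
\def\TT{\mathbb{T}}
\def\CC{\mathbb{C}}
\def\RR{\mathbb{R}}
\def\PP{\mathbb{P}}
\def\Ad{\mathbb{A}}
\def\OO{\mathcal{O}}
\def\cA{\mathcal{A}}
\def\cG{\mathcal{G}}
\def\cJ{\mathcal{J}}
\def\cB{\mathcal{B}}
\def\fg{\mathfrak{g}}
\def\fh{\mathfrak{h}}
\def\fm{\mathfrak{m}}
\def\be{\mathbf{e}}
\def\eps{\varepsilon}
\def\Qp{\overline{\QQ}_p}
\def\Fr{\mathrm{Fr}}
\def\GL{\mathrm{GL}}
\def\SO{\mathrm{SO}}
\def\Sp{\mathrm{Sp}}
\def\Un{\mathrm{U}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
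\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Density of distinguished automorphic points]{On density of distinguished automorphic points in pseudo-deformation rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F80 (primary); 11F33, 11F67, 14M27 (secondary)}
\keywords{pseudo-representations; Hecke algebras; automorphic periods; spherical varieties}

\begin{abstract}
Let $G$ be a reductive group over $\QQ$ which is compact at infinity and whose automorphic representations have Galois representations attached to them. Let $H$ be any connected spherical subgroup, and let $e$ be the dimension of a Borel subgroup of the dual group of $G/H$. We prove that, in every level, the number of automorphic representations of weight at most $k$ with non-zero $H$-period is $\gg k^e$. This is the order of magnitude suggested by the relative Langlands program. We also prove a Gouv\^{e}a--Mazur theorem for periods: for large split primes $p$, every component of the Zariski closure of these representations in the pseudo-deformation space has dimension at least $1+e$. No hypothesis is made on the residual representation.
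\end{abstract}

\maketitle

\section{Introduction}

Automorphic forms of fixed level and varying weight give a countable set of points in a deformation space of Galois representations, and density theorems say that this set has a large Zariski closure. Many arithmetic questions concern only those forms whose period over a subgroup $H\subset G$ is non-zero. Such forms are called \emph{distinguished}. Depending on $H$, distinction detects a functorial lift, the non-vanishing of an $L$-value, or both. So one would like to know how many distinguished forms there are and how large their Zariski closure is.

The conjectures of Sakellaridis--Venkatesh (\cite{SV}) suggest one answer to both questions. They attach a dual group $G_X^\vee$ to a spherical variety $X=G/H$ (see also \cite{KS}), and predict that the distinguished forms come from $G_X^\vee$-valued parameters at which a certain $L$-value is non-zero. Let $e$ be the dimension of a Borel subgroup of $G_X^\vee$. One expects about $k^e$ such parameters of weight at most $k$, lying in a deformation space of Krull dimension $1+e$. We prove both lower bounds, without constructing any lift from $G_X^\vee$ and without using any formula for the period.

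\subsection{History}
Using their infinite fern, Gouv\^{e}a and Mazur (\cite{GM}) bounded the dimension of the closure of the modular points from below. B\"{o}ckle (\cite{Bo}) deduced big $R=\TT$ theorems for irreducible residual representations. Deo (\cite{D}) obtained such theorems for reducible ones under a cyclicity hypothesis, and Zhang (\cite{Z}) has pursued the reducible case further. For unitary groups, density has been studied by Chenevier, Allen, Hellmann--Margerin--Schraen and Hernandez--Schraen (\cite{C1}, \cite{A}, \cite{HMS}, \cite{HS}). These works concern the set of all automorphic points.

The non-vanishing of periods has mostly been studied one pair $(G,H)$ at a time. For the Gan--Gross--Prasad pairs, the existence of non-vanishing twists is proved in \cite{BLZZ} and \cite{BCZ}, mean values are obtained in \cite{NV}, a quantitative result in low rank is given in \cite{MRY}, and definite orthogonal groups are treated by equidistribution in \cite{Eq}. We do not know of a lower bound of the expected order for general spherical subgroups in the literature.

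\subsection{Aim and Setup}
Let $G$ be a connected reductive group over $\QQ$ with $G(\RR)$ compact, and let $U\subset G(\Ad_f)$ be a compact open subgroup. An automorphic representation $\pi$ has \emph{level $U$} if $\pi^U\neq0$. Its component at infinity is an algebraic representation $V_\lambda$. We fix a Weyl-invariant norm on weights and say that $\pi$ has \emph{weight at most $k$} if $|\lambda|\le k$.

Let $H\subset G$ be a connected $\QQ$-subgroup such that $X=G/H$ is spherical, i.e.\ a Borel subgroup of $G_\CC$ has an open orbit on $X_\CC$. We call $\pi$ \emph{distinguished} if
$$f\longmapsto\int_{H(\QQ)\backslash H(\Ad)}f(h)\,dh$$
is non-zero on the $U$-fixed automorphic forms of type $\pi$. Let $\fh^\perp\subset\fg^*$ be the annihilator of the Lie algebra of $H$. By a theorem of Knop, $\CC[\fh^\perp]^H$ is a polynomial ring on homogeneous generators $J_1,\dots,J_r$, whose degrees are the degrees of the Weyl group of $G_X^\vee$. We put
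$$e(X)=\deg J_1+\dots+\deg J_r.$$
This is the dimension of a Borel subgroup of $G_X^\vee$.

Our only further hypothesis is that Galois representations with the expected Frobenius traces and Hodge--Tate weights are attached to the automorphic representations of $G$. It is stated precisely in Setup~\ref{basic}, and it does not involve $H$. \emph{It holds unconditionally when $G$ is a product of definite unitary groups over totally real fields different from $\QQ$.} For the other definite unitary, special orthogonal and symplectic groups, it follows from the weak transfer of \cite{Sh}, which is stated there conditionally on the weighted fundamental lemma.

\subsection{Main results}
\begin{thmA}[see Theorem~\ref{mainthm}]\label{thma}
Suppose we are in Setup~\ref{basic}. There exists $c>0$ such that, for all large $k$, there are at least $ck^{e(X)}$ distinguished automorphic representations of level $U$ and weight at most $k$ with pairwise distinct systems of Hecke eigenvalues.
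\end{thmA}

Let $\TT$ be the big $p$-adic Hecke algebra of level $U$ (see \S\ref{heckesec}). Each of its local factors is a quotient of a universal pseudo-deformation ring. So Zariski closures in $\Spec\TT$ are Zariski closures in the pseudo-deformation spaces.

\begin{thmA}[see Theorem~\ref{mainthm}]\label{thmb}
Suppose we are in Setup~\ref{basic}, and let $p$ be a sufficiently large prime which splits completely in the field $E$ appearing there. Let $Z$ be any irreducible component of the Zariski closure of the distinguished points of $\Spec\TT$. Then:
\begin{enumerate}
\item $Z$ has Krull dimension at least $1+e(X)$.
\item There exists $c>0$ such that, for all large $k$, $Z$ contains at least $ck^{e(X)}$ distinguished points of weight at most $k$.
\end{enumerate}
\end{thmA}

Thus a single distinguished form is congruent to $\gg k^{e(X)}$ others of weight at most $k$. The constant function is always distinguished, so this applies in particular at the Eisenstein maximal ideal which it defines.

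\subsection{The exponent $e(X)$}\label{tablesec}
Let $d$ be the dimension of a Borel subgroup of $G_\CC$. There are $O(k^d)$ automorphic representations of level $U$ and weight at most $k$ altogether. Here are some values of $e(X)$. For groups over a totally real field $F$, they must be multiplied by $[F:\QQ]$.
\begin{center}
\begin{tabular}{l|l|l|c}
$G$ & $H$ & $e(X)$ & $e(X)=d$\\ \hline
$\Un(a+b)$, $1\le a\le b$ & $\Un(a)\times\Un(b)$ & $a(a+1)$ & no\\
$\Un(2n)$ & $\Sp(2n)$ & $n(n+1)/2$ & no\\
$\SO(4n)$ & $\Un(2n)$ & $n(n+1)$ & no\\
$\SO(n+1)$, $n\ge3$ & $\SO(n)$ & $2$ & no\\
$\Un(n)$ & $\SO(n)$ & $n(n+1)/2$ & yes\\
$\Sp(2n)$ & $\Un(n)$ & $n(n+1)$ & yes\\
$\SO(n)\times\SO(n+1)$ & $\SO(n)$ & $n(n+1)/2$ & yes\\
$\Un(n)\times\Un(n+1)$ & $\Un(n)$ & $(n+1)^2$ & yes
\end{tabular}
\end{center}
In the last four rows, Theorem~\ref{thma} says that a positive proportion of all automorphic representations are distinguished. In the first four rows the distinguished ones form a thin set. For instance, for the Friedberg--Jacquet period on $\Un(2a)$ we obtain the exponent $a(a+1)$ which is expected for the number of all forms of symplectic type.

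\subsection{Sketch of proofs of main results}
The period is integration against a bounded $p$-adic measure $L$, which we view as a vector of power series. If $t\in\TT$ vanishes at the distinguished points of weight at most $k$, then $tL$ vanishes modulo $p$ to order $\gg k$. So both theorems follow from a \emph{zero estimate}: an ideal $J\subset\TT/p$ such that $JL$ vanishes to order $k$ has colength $\gg k^{e(X)}$ (Theorem~\ref{zero}).

The zero estimate comes from the map $\Phi$ on $\fg^*$, in characteristic $p$, whose coordinates are the coefficients of $I(\eps x+\Fr\,x)$. Here $I$ runs over invariant polynomials and $\Fr$ is the Frobenius. We show that $\Phi^{-1}(0)$ has dimension at most $\dim G-d$, and that $\Phi(\fh^\perp)$ has dimension at least $e(X)$. By Sen theory, the Casimir operators are limits of Hecke operators. Their symbols are made from $\Phi$, and this links $\Phi$ to $\TT$.

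The main difficulty is that $\Phi(\fh^\perp)$ is in general a proper subvariety of the image of $\Phi$, so the generic behaviour of the symbols of Hecke operators says nothing about it. We therefore construct a weighted blow-up of $\TT$ on which $\Phi$ is controlled by the Hecke operators at \emph{every} point (Proposition~\ref{blowup} and Corollary~\ref{control}).

Several ingredients are borrowed. The relation between Sen polynomials and infinitesimal characters is due to Dospinescu--Pa\v{s}k\={u}nas--Schraen (\cite{DPS}) and Pa\v{s}k\={u}nas--Quast (\cite{PQ}). The idea of computing the symbol of a Casimir operator at radii close to $1$ and extracting its coefficients in $\eps$ is due to Sorgdrager (\cite{So}), who used it to bound Gelfand--Kirillov dimensions for $\GL_2$. Lemma~\ref{stab} and Proposition~\ref{gk} adapt his method to families. The use of the density of algebraic vectors follows Emerton (\cite{Em}). The map $\Phi$ is a Frobenius twist of the argument shift of Mishchenko--Fomenko (see \cite{PY}), and its zero fibre is a slice of the nilpotent bicone of \cite{CM}.

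\subsection{Remarks on general case}
We prove lower bounds only. The exponent in Theorem~\ref{thma} is optimal when $e(X)=d$, and also when $G=H\times H$ with $H$ diagonal. We expect it to be optimal always, but we do not prove this. The constant $c$ is not explicit, and our method does not give non-vanishing for a set of density one.

\subsection{Structure of the paper}
Section~\ref{prelim} fixes the setup and collects lemmas on measures and filtrations. Section~\ref{phisec} studies $\Phi$ and uses no automorphic forms. Section~\ref{compsec} proves the zero estimate, and Section~\ref{mainsec} deduces the main theorem. Section~\ref{appsec} gives an application.

\section{Preliminaries}\label{prelim}

\subsection{Notations and setup}
We keep the notation of the introduction and put $N=\dim G-d$, the dimension of the flag variety. Note that $H$ is reductive, as $H(\RR)$ is compact. For a point $z$ of a scheme of finite type over a field, $\dim z$ denotes the dimension of its closure.

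\begin{setup}\label{basic}
We assume that there exist:
\begin{enumerate}
\item a finite Galois extension $E\subset\CC$ of $\QQ$, a split maximal torus of $G_E$, and a finite set of primes $S$ outside which $E$ is unramified and $U$ is a product of hyperspecial subgroups;
\item a Weyl-stable multiset $\Sigma$ of $n_0$ cocharacters spanning the rational cocharacter space, a Weyl-invariant function $\kappa:\Sigma\to\QQ$, and a non-zero polynomial $R$ on weights with rational coefficients;
\item for each prime $w$ of $E$ above a prime $\ell\notin S$ which splits completely in $E$, a Hecke operator $t_w$ at $\ell$ with coefficients in $\ZZ[1/\ell]$,
\end{enumerate}
with the following property. Let $p$ be a large prime which splits completely in $E$, let $\iota:\CC\simeq\Qp$, and let $\pi$ have level $U$ and weight $\lambda$ with $R(\lambda)\neq0$. Then there is a continuous representation $\rho_\pi:G_{E,Sp}\to\GL_{n_0}(\Qp)$ with $\tr\rho_\pi(\mathrm{Frob}_w)=\iota\,t_w(\pi)$ for $w\nmid p$, whose Hodge--Tate weights at the place given by $\iota$ are
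\begin{equation}\label{ht}
\langle\mu,\lambda+\varrho\rangle+\kappa(\mu),\qquad\mu\in\Sigma.
\end{equation}
Here $\varrho$ is half the sum of the positive roots, and $G_{E,Sp}$ is the Galois group of the maximal extension of $E$ unramified at the finite places outside $S\cup\{p\}$.
\end{setup}

For a definite unitary group over $F\neq\QQ$, Galois representations are provided by \cite[Corollaire 5.3]{La}, \cite{MW} and \cite{CH}. We take $E$ to be the Galois closure of the CM field, and $\rho_\pi$ to be the sum of the conjugates of this representation over a CM type. For a product of groups, we take direct sums over a common field $E$. The same construction applies to the other classical groups once the transfer of \cite{Sh} is granted. The polynomial $R$ serves to discard the weights whose transfer is not regular.

For $1\le q\le n_0$, let $I_q\in E[\fg^*]^G$ correspond under Chevalley's isomorphism to the $q$-th elementary symmetric function of $\Sigma$. We only use those $q$ with $I_q\neq0$. As $\Sigma$ spans, $E[\fg^*]^G$ is finite over the ring generated by the $I_q$, and their common zero locus is the nilpotent cone. Let $z_q$ be the central element of the enveloping algebra which acts on $V_\lambda$ by the $q$-th elementary symmetric function of the numbers \eqref{ht}. It has degree $q$ and principal symbol $I_q$.

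We now fix $p$ and $\iota$ as in Setup~\ref{basic}. We take $p>\max(n_0,2)$, outside $S$, and so large that the following hold:
\begin{itemize}
\item $H\subset G$ extends to a closed immersion of reductive groups over $\ZZ_p$, and $U=U^pG(\ZZ_p)$;
\item modulo $p$, the Lie algebra has a non-degenerate invariant form, the $I_q$ define the nilpotent cone, and nilpotent orbits behave as in characteristic $0$ (see \cite{Ja});
\item the conclusion of Proposition~\ref{image} holds.
\end{itemize}
Let $\OO$ be the ring of integers of a sufficiently large finite unramified extension of $\QQ_p$, with residue field $\FF$. A bar denotes reduction modulo $p$.

\subsection{Iwasawa algebras}
Let $K=\ker(G(\ZZ_p)\to G(\FF_p))$ and $K_H=K\cap H(\ZZ_p)$. These are uniform pro-$p$ groups. Choose a basis $(x_i)$ of $\fg_{\ZZ_p}$ whose last elements form a basis of $\fh_{\ZZ_p}$, and put $b_i=\exp(px_i)-1\in\Lambda:=\OO\llbracket K\rrbracket$. Every element of $\Lambda$ is uniquely an ordered series $\sum c_\alpha b^\alpha$. For rational $0<s<1$, put
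$$v_s\Big(\sum c_\alpha b^\alpha\Big)=\min_\alpha\big(v_p(c_\alpha)+s|\alpha|\big).$$
The algebra $D(K)$ of locally analytic distributions consists of the series over $\OO[1/p]$ with $v_p(c_\alpha)+s|\alpha|\to\infty$ for every $s>0$. By \cite[\S4, Theorem 4.5]{ST}, $v_s$ is a valuation on $D(K)$, and the graded ring of $\Lambda$ is the commutative polynomial ring $\FF[\eps,x]=\FF[\eps][\fg^*]$. Here $\eps$ and $x_i$ are the initial forms of $p$ and $b_i$.

Let $I$ be the maximal ideal of $\bar\Lambda$ and let $\ord$ be the $I$-adic order. Then $\gr\bar\Lambda=\FF[\fg^*]$. The left module $\Lambda_X=\OO\llbracket K/K_H\rrbracket$ consists of the series in the first $\dim X$ variables, and $\gr\bar\Lambda_X=\FF[\fh^\perp]$. The order of a vector is the least order of its entries.

Let $\Fr:(x_i)\mapsto(x_i^p)$ be the Frobenius of $\fg^*_\FF$. Define polynomials $\Phi_{q,i}$ by
$$I_q(\eps x+\Fr\,x)=\sum_i\eps^i\Phi_{q,i}(x),$$
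and let $\Phi=(\Phi_{q,i})$ be the resulting map from $\fg^*_\FF$ to an affine space. Put
$$s_j=\frac1{p^j(p-1)},\qquad P_{q,j}=\sum_i\eps^i\Phi_{q,i}^{p^j}.$$

\begin{lem}\label{symbol}
For all large $j$, the initial form of $z_q\in D(K)$ for $v_{s_j}$ is $P_{q,j}$ times an integer power of $\eps$. Moreover, $v_{s_j}(z_q)\to-\infty$ as $j\to\infty$.
\end{lem}
\begin{proof}
The Lie algebra element $x_i$ is the distribution $p^{-1}\log(1+b_i)$. For $s=s_j$, the terms of least valuation in this series are those of degrees $p^j$ and $p^{j+1}$. So its valuation is $\frac1{p-1}-j-1$ and its initial form is $\eps^{-j-2}(\eps x_i^{p^j}+x_i^{p^{j+1}})$. For large $j$, the terms of degree less than $q$ in $z_q$ are therefore negligible. As $I_q$ has coefficients in $\FF_p$, we have $I_q(\eps\Fr^jx+\Fr^{j+1}x)=P_{q,j}$, and this is non-zero.
\end{proof}

\subsection{Background results}
\begin{thm}[Knop]\label{knop}
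The ring $\CC[\fh^\perp]^H$ is a polynomial ring $\CC[J_1,\dots,J_r]$. It is finite over the image of $\CC[\fg^*]^G$, and the map $J:\fh^\perp\to\CC^r$ is flat.
\end{thm}
\begin{proof}
See \cite[Satz 6.6, Satz 7.1, Korollar 7.2]{Kn}.
\end{proof}

\begin{thm}[Pa\v{s}k\={u}nas--Quast]\label{sen}
Let $\tau$ be a continuous pseudo-representation of $G_{\QQ_p}$ with values in a complete local Noetherian $\OO$-algebra $A$ with finite residue field. There is a monic polynomial, whose coefficients are rigid analytic functions on the generic fibre of $A$, which specializes at each point to the Sen polynomial of the semi-simple representation given by $\tau$.
\end{thm}
\begin{proof}
This is the case of $\GL_n$ of the main construction of \cite{PQ}.
\end{proof}

\begin{lem}\label{krull}
Let $A$ be a ring which is complete for a decreasing filtration indexed by $\ZZ_{\ge0}$, with $\gr A$ a polynomial ring over a field. Let $Q$ be a finitely generated $A$-module of projective dimension at most $l$, with a good filtration. Then every component of the support of $\gr Q$ has codimension at most $l$.
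\end{lem}
\begin{proof}
There is a convergent spectral sequence from $\Ext^*_{\gr A}(\gr Q,\gr A)$ to $\gr\Ext^*_A(Q,A)$ (see \cite[\S3]{Bj}). Localize it at the generic point of a component of codimension $h$. The first page is then non-zero exactly in degree $h$. Hence $\Ext^h_A(Q,A)\neq0$, and $h\le l$.
\end{proof}

\subsection{Hecke algebras and the period measure}\label{heckesec}
Let $\Omega=G(\QQ)\backslash G(\Ad_f)/U^p$. It is a finite disjoint union of spaces $\Delta_i\backslash G(\ZZ_p)$ with $\Delta_i$ finite. As $K$ is torsion free, the module $M$ of $\OO$-valued measures on $\Omega$ is a finite free right $\Lambda$-module. Let $\TT$ be the closed $\OO$-subalgebra of $\mathrm{End}_\Lambda(M)$ generated by the transposes of the $t_w$ with $w\nmid p$.

Let $\cA_k$ be the space of functions $\Omega\to\QQ_p$ whose pullbacks to $G(\ZZ_p)$ are sums of matrix coefficients of the $V_\lambda$ with $|\lambda|\le k$. An automorphic form $f(g_f,g_\infty)$ of level $U$ and weight at most $k$ is a regular function of $g_\infty$. So we can apply $\iota$ to it and substitute $g_p$ for $g_\infty$. This gives the usual Hecke-equivariant bijection $f\mapsto\varphi_f$ onto $\cA_k\otimes\Qp$. In particular, $\TT$ acts semi-simply on this space. The number of $\pi$ of weight at most $k$, and hence the number of systems of eigenvalues, is
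\begin{equation}\label{count}
O\Big(\sum_{|\lambda|\le k}\dim V_\lambda\Big)=O(k^d).
\end{equation}

The form $f$ is $H(\RR)$-invariant if and only if $\varphi_f$ is $H(\ZZ_p)$-invariant. We write $\cA_k^H$ for the subspace of such functions. For them, $\varphi_f(h)=\iota f(h,1)$ for all $h\in H(\Ad_f)$. So the period of $f$ is, up to a non-zero constant, the integral of $\varphi_f$ against
$$L=\sum_h\delta_h,\qquad h\in H(\QQ)\backslash H(\Ad_f)/(U^p\cap H(\Ad_f^p))K_H.$$
(All the points have the same mass because $K_H$ is torsion free.) This is a non-zero measure on $\Omega/K_H$, invariant under $H(\ZZ_p)$. An $\OO$-algebra map $\TT\to\Qp$ is a \emph{distinguished point of weight at most $k$} if $L$ is non-zero on the corresponding eigenspace in $\cA_k^H\otimes\Qp$. These are exactly the systems of eigenvalues of the distinguished $\pi$ of weight at most $k$.

\begin{lem}\label{dense}
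A locally analytic distribution on $\Omega$ which kills $\varphi_f$ for all $f$ of weight $\lambda$ with $R(\lambda)\neq0$ is zero.
\end{lem}
\begin{proof}
Embed $G(\ZZ_p)$ in some $\ZZ_p^a$. By Amice's theorem on Mahler expansions, polynomials are dense in the locally analytic functions on $\ZZ_p^a$. Restricting and averaging over the $\Delta_i$, we see that $\bigcup_k\cA_k$ is dense in the locally analytic functions on $\Omega$. Choose a non-zero central element $z$ of the enveloping algebra which kills all $V_\lambda$ with $R(\lambda)=0$. Our distribution is then killed by $z$. As $M\otimes_\Lambda D(K)$ is free over the domain $D(K)$, it is zero.
\end{proof}

\begin{lem}
The ring $\TT$ is a finite product of local rings $\TT_\fm$. Each of them is a quotient of the universal deformation ring of a pseudo-representation of $G_{E,Sp}$, and hence is Noetherian.
\end{lem}
\begin{proof}
The ring $\TT$ is profinite, and the kernel of its action on the finite module $M\otimes_\Lambda\FF$ is topologically nilpotent. This gives the first claim. By Lemma~\ref{dense}, $\TT$ is a compact subring of $\prod_\pi\Qp$, the product being over the $\pi$ with $R(\lambda)\neq0$. By Chebotarev's theorem, $(\tr\rho_\pi)_\pi$ takes values in $\TT$. It is a continuous pseudo-representation whose values generate $\TT$ topologically. The universal deformation rings exist and are Noetherian by \cite[Propositions 3.3 and 3.7]{C2}.
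\end{proof}

Fix a maximal ideal $\fm$, which we may assume has residue field $\FF$, and generators $u_1,\dots,u_{r'}$ of $\fm\TT_\fm$. The summand $M_\fm$ is free over the local ring $\Lambda$, say of rank $m$. We identify it with the module of column vectors, so that $\TT_\fm\subset M_m(\Lambda)$. The $\fm$-part of the module of measures on $\Omega/K_H$ becomes the module $\Lambda_X^m$ of column vectors. A product of $m$ commuting nilpotent matrices in $M_m(\FF)$ is zero. Hence
\begin{equation}\label{nil}
\text{the matrices in $\fm^m\TT_\fm$ have their entries in the maximal ideal of $\Lambda$.}
\end{equation}

\begin{prop}\label{casimir}
For each $q$, there is a power series $Z_q$ over $\OO[1/p]$, convergent on the open unit polydisc, such that $Z_q(u_1,\dots,u_{r'})=z_q\cdot\mathrm{Id}$ in $M_m(D(K))$.
\end{prop}
\begin{proof}
The generic fibre of $\TT_\fm$ is closed in the open unit polydisc, which is a Stein space. So Theorem~\ref{sen} gives a series $Z_q$ whose value at each $\pi$ belonging to $\fm$ with $R(\lambda)\neq0$ is the $q$-th elementary symmetric function of the numbers \eqref{ht}. By \eqref{nil}, $Z_q(u)$ converges for every $v_s$. For $\nu\in M_\fm$, the distributions $Z_q(u)\nu$ and $\nu z_q$ agree on all the functions of Lemma~\ref{dense}, and so they are equal. Finally, $z_q$ is central in $D(K)$.
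\end{proof}

\subsection{Some miscellaneous results}
The next lemma is a quantitative form of the density of algebraic functions.

\begin{lem}\label{approx}
Let $H'$ be $H$ or the trivial group. There exists $c>0$ such that the following holds for all large $k$. Let $\nu$ be an $H'(\ZZ_p)$-invariant $\OO$-valued measure on $\Omega/K_{H'}$ which kills $\cA_k^{H'}$. Then the series $\sum c_\alpha b^\alpha$ which describes $\nu$ on any $K$-orbit satisfies $v_p(c_\alpha)+|\alpha|\ge ck$ for all $\alpha$.
\end{lem}
\begin{proof}
Let $A$ be the commutative power series ring over $\OO$ in the relevant $b_i$, with maximal ideal $\mathfrak n$. Call a function $\ZZ_p^a\to A$ \emph{good} if, for every $h\ge1$, it is congruent modulo $\mathfrak n^h$ to an $A$-linear combination of $\ZZ_p$-valued polynomials of degree $O(h)$. Good functions form a ring.

Let $\eta=\sum_\beta\eta_\beta\binom\xi\beta$ be a locally analytic function $\ZZ_p^a\to\ZZ_p$. By Amice's theorem, $v_p(\eta_\beta)+1\ge c_0|\beta|$ for some $c_0>0$. So $\eta$ is good. Moreover
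$$(1+b_i)^{\eta(\xi)}=\prod_\beta\sum_{j\ge0}\big((1+b_i)^{\eta_\beta}-1\big)^j\binom{\binom\xi\beta}{j},\qquad(1+b_i)^{\eta_\beta}-1\in\mathfrak n^{v_p(\eta_\beta)+1}.$$
In the expanded product, a term of degree $n$ in $\xi$ has a coefficient of $\mathfrak n$-adic order at least $c_0n$. So $(1+b_i)^\eta$ is good as well.

The series in the statement is $\int\psi\,d\nu$. Here $\psi$ is $\prod_i(1+b_i)^{y_i}$ on the given orbit, in the coordinates $\prod_i\exp(py_ix_i)$, and is zero elsewhere. Let $\psi'$ be the sum of the translates of $\psi$ under $H'(\ZZ_p)/K_{H'}$. As $H'$ is reductive, it is the stabilizer of a vector in a representation of $G$. This identifies $G(\ZZ_p)/H'(\ZZ_p)$ with a closed submanifold of some $\ZZ_p^a$. By the previous paragraph, each pullback of $\psi'$ to this submanifold extends to a good function.

Polynomials of degree $O(h)$ restrict to $H'$-invariant matrix coefficients of weight $O(h)$. Summing over the $\Delta_i$, we find that $(\prod_i|\Delta_i|)\psi'$ is congruent modulo $\mathfrak n^h$ to an $A$-linear combination of $\ZZ_p$-valued functions in $\cA_{O(h)}^{H'}$. So a fixed non-zero integer multiple of $\int\psi\,d\nu$ lies in $\mathfrak n^h$ for some $h\gg k$.
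\end{proof}

We next compare initial forms in characteristics $0$ and $p$. Let $\mathcal R=\Lambda\llbracket Y\rrbracket$, with finitely many central variables $Y_i$. For rational $0<s<1$ and $\theta_i>0$, let $v_{s,\theta}$ be the valuation giving $p$, $b_i$, $Y_i$ the weights $1$, $s$, $\theta_i$. For a left submodule $\cJ\subset\mathcal R^m$, let $\ini_{s,\theta}(\cJ)\subset\FF[\eps,x,Y]^m$ be the module generated by the initial forms of its elements.

Let $\bar\cJ$ be the image of $\cJ$ in $\bar{\mathcal R}^m$. For positive integers $a=(a_i)$, we define $\ini_a(\bar\cJ)\subset\FF[x,Y]^m$ by giving $b_i$ and $Y_i$ the weights $1$ and $a_i$. We define $\ini_{\rm lex}(\bar\cJ)$ by minimizing first the total degree in $Y$ and then the total degree in $b$.

\begin{lem}\label{stab}
Suppose $\mathcal R^m/\cJ$ has no $p$-torsion.
\begin{enumerate}
\item For all small $s$, we have $\ini_{s,sa}(\cJ)\subset\ini_a(\bar\cJ)[\eps]$.
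\item There exists $\theta>0$ such that $\ini_{s,(\theta,\dots,\theta)}(\cJ)\subset\ini_{\rm lex}(\bar\cJ)[\eps]$ for all small $s$.
\end{enumerate}
\end{lem}
\begin{proof}
Give the term $c\,b^\alpha Y^\beta$ the value $(v_p(c),|\alpha|+a\cdot\beta)$ in case (1) and $(v_p(c),|\beta|,|\alpha|)$ in case (2). Let $\nu$ be the lexicographic minimum of these values over the terms of an element, and write $v$ for $v_{s,\theta}$. On terms, $v$ is a linear function of $\nu$.

Any finite set of elements has the same initial forms for $\nu$ and for $v$ once the parameters are small. Any finite set of strict inequalities between values of $\nu$ is then preserved too. In case (2), ``small'' means that $\theta$ is small and that $s$ is small in terms of $\theta$. In particular, $\nu$ is a valuation with graded ring $\FF[\eps,x,Y]$. Since there is no $p$-torsion, $\ini_\nu(\cJ)$ is contained in the right hand side of the claimed inclusion.

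Choose $\rho_1,\dots,\rho_n\in\cJ$ whose initial forms generate $\ini_\nu(\cJ)$. We claim that every $\rho\in\cJ$ can be written as $\sum q_i\rho_i$ with $\nu(q_i)+\nu(\rho_i)\ge\nu(\rho)$. Indeed, the tuples $(q_i)$ satisfying these inequalities form a compact set. For each value $\gamma$, those with $\nu(\rho-\sum q_i\rho_i)\ge\gamma$ form a closed subset. The values are well ordered, and these subsets are non-empty by transfinite induction: cancel the initial form at a successor, and use compactness at a limit. Their intersection is non-empty, which proves the claim.

Choose finitely many $\nu$-homogeneous generators of the module of syzygies of the $\ini_\nu(\rho_i)$. By the claim, each of them is the initial part of an exact syzygy of the $\rho_i$. Now take the parameters so small that the $\rho_i$ and these exact syzygies have the same initial parts for $v$ as for $\nu$.

Let $\rho=\sum q_i\rho_i$ be non-zero and put $\mu=\min_i(v(q_i)+v(\rho_i))$. If $\mu<v(\rho)$, the terms of weight $\mu$ form a syzygy of the initial forms. Subtracting a combination of our exact syzygies from $(q_i)$ then increases $\mu$. The values of $v$ are discrete, so we reach $\mu=v(\rho)$ in finitely many steps. Then $\ini_v(\rho)\in\ini_\nu(\cJ)$.
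\end{proof}

\section{Properties of $\Phi$}\label{phisec}

\subsection{The zero fibre}
The following argument is in the spirit of the proof that the global nilpotent cone is isotropic (\cite{Lau}).

\begin{prop}\label{fibre}
The dimension of $\Phi^{-1}(0)$ is at most $N$.
\end{prop}
\begin{proof}
We work over $\overline\FF_p$ and identify $\fg^*$ with $\fg$. If $\Phi(x)=0$, then every linear combination of $x$ and $\Fr\,x$ is nilpotent. It suffices to bound the dimension of a smooth irreducible subvariety $V\subset\Phi^{-1}(0)$ contained in one nilpotent orbit $O$. We may replace $V$ by a non-empty connected variety \'etale over it. So we can write $x=g\cdot y_0$ on $V$, with $y_0\in O$ fixed and $g:V\to G$.

Let $\cB$ be the flag variety. We view $T^*\cB$ as the variety of pairs $(\mathfrak b,y)$ with $y$ in the nilradical of $\mathfrak b$, and let $\omega$ be its symplectic form. The Steinberg variety is a finite union of conormal bundles, up to a sign in one factor. Hence two maps $V\to T^*\cB$ with the same component $y$ pull $\omega$ back to the same form. If this component is $x$, we may compute with the map $g\cdot(\mathfrak b_0,y_0)$. So the pullback is then, up to sign, the restriction $\omega_O$ of the Kirillov--Kostant form of $O$.

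The map $(x,w)\mapsto\Fr\,x+wx$ sends a dense open subset of $V\times\Ad^1$ into a single nilpotent orbit. Take the Jacobson--Morozov parabolic of this element, and use a Zariski local section of the projection from $\cB$ to the partial flag variety. This gives a rational map $\beta:V\times\PP^1\dashrightarrow\cB$ such that $\Fr\,x+wx$ lies in the nilradical of $\beta(x,w)$. It is defined outside codimension $2$, so it is a morphism after shrinking $V$. Put
$$h_w=(\beta(\cdot,w),\ \Fr\,x+wx):V\to T^*\cB.$$
Then $h_w^*\omega$ is a polynomial in $w$ whose coefficients are $2$-forms on $V$. As $\omega$ is homogeneous of degree $1$ along the fibres, $w^{-1}h_w^*\omega$ is the pullback of $\omega$ by $(\beta(\cdot,w),x+w^{-1}\Fr\,x)$. This is regular at $w=\infty$, with value $\pm\omega_O$. Therefore
\begin{equation}\label{linear}
h_w^*\omega=h_0^*\omega\pm w\,\omega_O.
\end{equation}

We have $h_0=\Fr(g)\cdot(\beta',\Fr\,y_0)$, where $\beta'$ maps $V$ to the Springer fibre of $\Fr\,y_0$. That fibre has dimension $N-\frac12\dim O$, and $\Fr(g)$ has zero differential. So at a general point of $V$, the kernel $T'$ of $dh_0$ has codimension at most $N-\frac12\dim O$. For $\xi,\xi'\in T'$, both $dh_w(\xi)$ and $dh_w(\xi')$ vanish at $w=0$. Thus $h_w^*\omega(\xi,\xi')$ is divisible by $w^2$. By \eqref{linear}, $T'$ is isotropic for $\omega_O$, and so $\dim T'\le\frac12\dim O$. Adding the two bounds gives $\dim V\le N$.
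\end{proof}

\subsection{The image of $\fh^\perp$}
This is the only place where we use that $X$ is spherical. The argument with a pencil of linear maps is familiar from the argument shift method (see \cite{PY}).

\begin{prop}\label{image}
If $p$ is large enough, the closure of $\Phi(\fh^\perp_\FF)$ has dimension at least $e(X)$.
\end{prop}
\begin{proof}
We first work over $\CC$. Put $V=\fh^\perp$ and $d_i=\deg J_i$. As $V$ is the complexification of a representation of the compact group $H(\RR)$, its generic orbits are closed, and so they have codimension $r$.

\textbf{Step 1:} \emph{The differentials $dJ_i$ are independent outside codimension $2$.} Suppose they are dependent along an irreducible divisor $\{f_0=0\}$. As $H$ is connected, $f_0$ transforms under a character $\chi$ of $H$. Its complex conjugate $\bar f_0$ transforms under $\chi^{-1}$. Put $f=f_0$ if $\chi=1$, and $f=f_0\bar f_0$ otherwise. Then $f$ is invariant and vanishes to order exactly $1$ along the divisor. So at a general point of the divisor, $df$ is a non-zero combination of the $dJ_i$ which vanishes on its tangent space. By flatness, the restriction of $J$ to the divisor has generic rank at least $r-1$. Hence the $dJ_i$ have rank $r$ there, which is a contradiction.

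\textbf{Step 2:} \emph{For general $x'\in V$, the map $x\mapsto(J_i(\eps x+x'))_i\in\CC[\eps]^r$ has generic rank $e(X)$.} This is clear if $\dim V\le1$, since $H$ then acts trivially. Otherwise, general $x,x'$ span a line $\PP^1\subset\PP(V)$ along which the $dJ_i$ are everywhere independent. They define a subbundle
$$\bigoplus_i\OO_{\PP^1}(1-d_i)\subset V^*\otimes\OO_{\PP^1}.$$
The infinitesimal action of $H$ defines a map $V^*\otimes\OO_{\PP^1}\to\fh^*\otimes\OO_{\PP^1}(1)$. Its kernel has rank $r$ and contains this subbundle, so it equals the subbundle. The quotient bundle $\mathcal F$ is thus globally generated and embeds in a sum of copies of $\OO_{\PP^1}(1)$. Hence its summands have degree $0$ or $1$, and $H^1(\PP^1,\mathcal F^\vee)=0$. It follows that
$$V\longrightarrow\bigoplus_iH^0(\PP^1,\OO_{\PP^1}(d_i-1))$$
is surjective. Up to a factor $\eps$, this is the differential at $x$ of our map, and its target has dimension $\sum d_i=e(X)$.

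\textbf{Step 3:} Put $\Psi(x,x')=(I_q(\eps x+x'))_q$ for $x,x'\in V$. By Theorem~\ref{knop}, $\CC[J]$ is finite over the ring generated by the $I_q|_V$. So $\Psi(x,x')$ determines $(J_i(\eps x+x'))_i$ up to finitely many choices. By Step 2, some minor $\delta(x,x')$ of size $e(X)$ of $\partial\Psi/\partial x$ is non-zero. Its coefficients lie in $E$. For large $p$, its reduction is non-zero and has degree less than $p$, and then $\delta(x,\Fr\,x)\neq0$. Since $\Phi(x)=\Psi(x,\Fr\,x)$ and $\Fr$ has zero differential, $\delta(x,\Fr\,x)$ is a minor of the differential of $\Phi|_{\fh^\perp}$. This proves the proposition.
\end{proof}

\section{Comparison between Hecke algebras and Iwasawa algebras}\label{compsec}

Let $Q=\Lambda^m$ be the left $\Lambda$-module of \emph{row} vectors, with basis $\be_1,\dots,\be_m$. The ring $\TT_\fm\subset M_m(\Lambda)$ acts on it by right multiplication.

\subsection{The closed fibre}
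\begin{prop}\label{gk}
We have $\dim_\FF\bar Q/(\bar Q\fm+I^{n+1}\bar Q)=O(n^N)$.
\end{prop}
\begin{proof}
Let $Y_i$ act on $Q$ as $u_i$, and let $\cJ$ be the kernel of $\Lambda\llbracket Y\rrbracket^m\to Q$. Take $\theta$ as in Lemma~\ref{stab}(2). Write $Z_q=\sum c_\beta Y^\beta$. As this series converges on the open polydisc, there is $B>0$ with $v_p(c_\beta)+\theta|\beta|\ge-B$ for all $\beta$.

Choose $j$ so large that Lemmas~\ref{symbol} and \ref{stab}(2) apply with $s=s_j$, and that $v_s(z_q)<-B$. By Proposition~\ref{casimir}, there is a partial sum $Z'$ of $Z_q$ with $v_s(Z'(u)-z_q\mathrm{Id})\ge0$. After multiplication by a power of $p$, the element
$$\be_iZ'(u)-Z'(Y)\be_i$$
lies in $\cJ$. Its first term has valuation less than $-B$, and its second term has valuation at least $-B$. So its initial form is $P_{q,j}\be_i$ times a power of $\eps$. By Lemma~\ref{stab}(2), $\Phi_{q,h}^{p^j}\be_i\in\ini_{\rm lex}(\bar\cJ)$ for all $h$ and $i$.

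Setting $Y=0$, we see that a power of each $\Phi_{q,h}$ kills the graded module of $\bar Q/\bar Q\fm$ for the $I$-adic filtration. By Proposition~\ref{fibre}, this graded module has dimension at most $N$.
\end{proof}

\subsection{A weighted blow-up}
Let $f_0=1,f_1,\dots,f_l$ be elements of $\TT_\fm$, and let $a=(a_0,\dots,a_l)$ be positive integers. Let $Y_i$ now act on $Q\llbracket Y_0\rrbracket$ as $f_iY_0$, and put
$$\cJ=\ker\big(\Lambda\llbracket Y_0,\dots,Y_l\rrbracket^m\to Q\llbracket Y_0\rrbracket\big),\qquad\cG=\FF[x,Y]^m/\ini_a(\bar\cJ).$$
The module $\cJ$ is homogeneous for the total degree in $Y$. So $\cG=\bigoplus_n\cG_n$ is graded by this degree, and it is generated by the $\be_i\in\cG_0$. Let
$$\Gamma\subset\fg^*_\FF\times\PP^l$$
be its support.

\begin{lem}\label{pure}
Every irreducible component of $\Gamma$ has dimension at least $d+N$.
\end{lem}
\begin{proof}
The commuting endomorphisms $Y_i-f_iY_0$, $1\le i\le l$, of $\bar\Lambda\llbracket Y\rrbracket^m$ form a regular sequence. Their Koszul complex is a free resolution of $\bar Q\llbracket Y_0\rrbracket$ of length $l$. By Lemma~\ref{krull}, every component of the support of $\cG$ in $\fg^*\times\Ad^{l+1}$ has dimension at least $\dim G+1$.
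\end{proof}

\begin{prop}\label{blowup}
The $f_i$ and $a_i$ can be chosen so that all the fibres of $\Gamma\to\PP^l$ have dimension at most $N$.
\end{prop}
\begin{proof}
By Proposition~\ref{gk} and Nakayama's lemma, we can fix $n$ such that the $\TT_\fm$-module $\bar Q/I^{n+1}\bar Q$ is generated by elements $w_1,\dots,w_h\in\bar Q$ with $h<\binom{n+N+1}{N+1}$.

Form a matrix over $\TT_\fm$ with $h$ rows and the following columns $C_\gamma$. The first $h$ columns form the identity matrix, and we give them the weight $\wt(\gamma)=0$. For each pair $\gamma=(\alpha,i)$ with $|\alpha|\le n$, there is one more column, which expresses $b^\alpha\be_i$ in terms of $w_1,\dots,w_h$ modulo $I^{n+1}\bar Q$. We give it the weight $\wt(\gamma)=|\alpha|$. Let $v_\gamma\in\bar Q$ be the combination of $w_1,\dots,w_h$ given by $C_\gamma$. Then $\ord v_\gamma\ge\wt(\gamma)$. Let $v_\gamma^*\in\FF[x]^m$ be its component of degree $\wt(\gamma)$. Note that $v^*_{(\alpha,i)}=x^\alpha\be_i$.

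For each set $A$ of $h$ columns, let $f_A$ be the corresponding minor, and put $a_A=1+\sum_{\gamma\in A}\wt(\gamma)$. These will be our $f_i$ and $a_i$. The first $h$ columns give $f_0=1$. For $\gamma\notin A$, Cramer's rule shows that
$$Y_Av_\gamma-\sum_{\sigma\in A}\pm Y_{(A\setminus\sigma)\cup\gamma}\,v_\sigma\in\bar\cJ.$$
Every term has weight at least $a_A+\wt(\gamma)$. Taking the component of that weight, we get
$$Y_Av^*_\gamma=\sum_{\sigma\in A}\pm Y_{(A\setminus\sigma)\cup\gamma}\,v^*_\sigma\quad\text{in }\cG.$$

Now specialize $Y$ to a non-zero point with coordinates in a field, say with $Y_A\neq0$. In the resulting module, the $x^\alpha\be_i$ with $|\alpha|\le n$ lie in the span of the $h$ elements $v_\sigma^*$, $\sigma\in A$. If its support had dimension at least $N+1$, then for some $i$ and some $N+1$ of the coordinates $x$, all the monomials in these coordinates would give linearly independent multiples of $\be_i$. This would force $h\ge\binom{n+N+1}{N+1}$.
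\end{proof}

We fix such a choice for the rest of this section.

\begin{prop}\label{algebraic}
Let $(x,z)$ be the generic point of a component of $\Gamma$. Then the point $(\Phi(x),z)$ has dimension $d$.
\end{prop}
\begin{proof}
Choose $j$ so large that Lemmas~\ref{symbol} and \ref{stab}(1) apply with $s=s_j$. Multiplying a long partial sum of $Z_q(u)$ by a power of $p$, we get $t_q\in\TT_\fm$ whose initial form for $v_s$ is the \emph{scalar} matrix $\eps^{n_q}P_{q,j}$, for some integer $n_q$. Choose an index $o$ with $Y_o(z)\neq0$. We claim that any $d+1$ of the elements
\begin{equation}\label{list}
(Y_i/Y_o)(z),\qquad P_{q,j}(\eps,x)
\end{equation}
are algebraically dependent over $\FF(\eps)$.

Represent the chosen elements by expressions $\tau_iY_{o_i}$, $1\le i\le d+1$, each of the form $1\cdot Y_{o_i}$ or $t_qY_o$. Put $\tau_0=1$, $o_0=o$ and $h_i=\tau_if_{o_i}\in\TT_\fm$. There are $\gg D^{d+1}$ monomials of degree $D$ in $d+2$ variables. So by \eqref{count}, for large $D$ there is a homogeneous polynomial $\Theta=\sum\Theta_\alpha W^\alpha$ of degree $D$ over $\OO$, non-zero modulo $p$, such that $\Theta(h_0,\dots,h_{d+1})$ kills $\cA_k$ for some $k\gg D^{1+1/d}$. By Lemma~\ref{approx} with $H'=1$, the matrix $\Theta(h)$ satisfies $v_s(\Theta(h))\gg D^{1+1/d}$.

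For each basis vector $\be$, the element
$$\sum_\alpha\Theta_\alpha\,(\be\tau^\alpha)\prod_iY_{o_i}^{\alpha_i}\ -\ (\be\,\Theta(h))\,Y_0^D$$
lies in $\cJ$. Some term of the sum has valuation $O(D)$ for $v_{s,sa}$. So for large $D$, the last term does not contribute in the lowest weight. The terms of lowest weight add up to
$$\Theta^*\big(\ini(\tau_0)Y_{o_0},\dots,\ini(\tau_{d+1})Y_{o_{d+1}}\big)\,\be,$$
where $\Theta^*$ is a non-zero homogeneous polynomial over $\FF[\eps]$ which does not depend on $\be$. This expression is either zero or the initial form of our element. In both cases it lies in $\ini_a(\bar\cJ)[\eps]$, by Lemma~\ref{stab}(1). So the scalar in front of $\be$ kills $\cG[\eps]$, and it vanishes at $(x,z)$. Dividing by $Y_o^D$ proves the claim.

By Lemma~\ref{pure} and Proposition~\ref{blowup}, $\dim z\ge d$. By the claim, $\dim z=d$, and each $P_{q,j}(\eps,x)$ is algebraic over $\FF(z)(\eps)$. Specializing $\eps$ to sufficiently many general elements of $\overline\FF$ and interpolating, we see that the coefficients $\Phi_{q,i}(x)^{p^j}$ are algebraic over $\FF(z)$.
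\end{proof}

\begin{cor}\label{control}
For every point $(x,z)$ of $\Gamma$, we have $\dim z\ge\dim\Phi(x)$.
\end{cor}
\begin{proof}
Let $\Gamma'$ be a component through the point. By Lemma~\ref{pure} and Proposition~\ref{algebraic}, the generic fibre of $\Phi\times\mathrm{id}$ on $\Gamma'$ has dimension at least $N$. Hence so does every non-empty fibre. So $\Gamma'$ has a point above $(\Phi(x),z)$ of dimension at least $\dim\Phi(x)+N$. This point lies above $z$. By Proposition~\ref{blowup}, its dimension is at most $\dim z+N$.
\end{proof}

\subsection{The zero estimate}
\begin{thm}\label{zero}
Let $\nu\in\bar\Lambda_X^m$ be a non-zero column vector. There exists $c>0$ such that the following holds for all large $k$. If $J\subset\TT_\fm/p$ is an ideal with $\ord(t\nu)\ge k$ for all $t\in J$, then
$$\dim_\FF(\TT_\fm/p)/J\ge ck^{e(X)}.$$
\end{thm}
\begin{proof}
For $n\ge0$, put
$$\mu_n=\min_{|\alpha|=n}\big(\ord(f^\alpha\nu)-a\cdot\alpha\big).$$
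As $f_0=1$, we have $\mu_n\le\ord\nu$. For $|\alpha|=n$, send $Y^\alpha\be_i$ to the component of degree $a\cdot\alpha+\mu_n$ of $\be_if^\alpha\nu\in\bar\Lambda_X$, and extend $\FF[x]$-linearly. Let $\rho=\sum q_{\alpha,i}Y^\alpha\be_i\in\bar\cJ$ have degree $n$ in $Y$ and weight $\omega$. Then $\ini_a(\rho)$ is sent to the component of degree $\omega+\mu_n$ of $\sum q_{\alpha,i}\be_if^\alpha\nu=0$. So we have defined an $\FF[x]$-linear map
$$\phi_n:\cG_n\longrightarrow\FF[\fh^\perp].$$
It is non-zero by the definition of $\mu_n$.

Let $D$ be the largest integer such that $n=(l+1)D$ satisfies $n\max_ia_i+\ord\nu<k$. Then $D\gg k$. Consider the forms $\Theta\in\FF[Y]$ of degree $D$ with $\Theta(f)\in J$. Let $\mathcal W$ be the span of their parts $\Theta^*$ of lowest $a$-weight. Passing to these parts preserves dimension, so
\begin{equation}\label{codim}
\dim_\FF\FF[Y]_D/\mathcal W\le\dim_\FF(\TT_\fm/p)/J.
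\end{equation}
Let $\Theta^*$ have weight $\omega$, and let $|\beta|=n-D$. Then $\phi_n(\Theta^*Y^\beta\be_i)$ is the component of degree $\omega+a\cdot\beta+\mu_n$ of $\be_if^\beta\Theta(f)\nu$. This degree is less than $k$, and $f^\beta\Theta(f)\in J$. So $\phi_n$ kills $\mathcal W\cG_{n-D}$.

Let $\mathbb K$ be the function field of $\fh^\perp_\FF$, and put $\cG'=\cG\otimes_{\FF[x]}\mathbb K$. We have shown that $\cG'/\mathcal W\cG'$ is non-zero in degree $n$. Let $\mathfrak c\subset\mathbb K[Y]$ be the annihilator of $\cG'$. It does not depend on $k$, so it is generated in degrees at most $D$ when $k$ is large.

Suppose $\mathfrak c$ and $\mathcal W$ have no common zero in $\PP^l_{\mathbb K}$. Then, after extending scalars, the ideal they generate contains a regular sequence of $l+1$ forms of degree $D$. Hence it contains all forms of degree greater than $(l+1)(D-1)$, and in particular those of degree $n$. As $\cG'$ is generated in degree $0$, this is a contradiction.

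So there is a point $(x,z)\in\Gamma$ such that $x$ is the generic point of $\fh^\perp_\FF$ and $\mathcal W$ vanishes at $z$. By Corollary~\ref{control} and Proposition~\ref{image}, $\dim z\ge e(X)$. The Hilbert function of the closure of $z$ in $\PP^l_\FF$ is therefore at least $\binom{D+e(X)}{e(X)}$ in degree $D$. By \eqref{codim},
$$\dim_\FF(\TT_\fm/p)/J\ge\binom{D+e(X)}{e(X)}\gg k^{e(X)}.\qedhere$$
\end{proof}

\section{Main theorem and its proof}\label{mainsec}

Let $\mathfrak a\subset\TT$ be the intersection of the kernels of all the distinguished points. It is a proper ideal, since the trivial representation is distinguished. So the following result contains both Theorem~\ref{thma} and Theorem~\ref{thmb}.

\begin{thm}\label{mainthm}
Let $\mathfrak p$ be a prime of $\TT$ which is minimal over $\mathfrak a$. Let $n(k)$ be the number of distinguished points of weight at most $k$ which factor through $\TT/\mathfrak p$. Then $n(k)\gg k^{e(X)}$ for large $k$, and $\TT/\mathfrak p$ has Krull dimension at least $1+e(X)$.
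\end{thm}
\begin{proof}
Let $\fm$ be the maximal ideal containing $\mathfrak p$. Choose $t_0\in\TT_\fm\subset\TT$ which lies in all the other minimal primes over $\mathfrak a$, but not in $\mathfrak p$. Then $t_0$ is non-zero at some distinguished point, so $t_0L\neq0$. Write $t_0L=p^hL'$, where $L'\in\Lambda_X^m$ has non-zero reduction $\nu$. The measure $L'$ is $H(\ZZ_p)$-invariant.

Let $\mathfrak j_k\subset\TT_\fm$ be the intersection of the kernels of the $n(k)$ points in the statement. Since $L$ and $\cA_k^H$ are defined over $\QQ_p$, this set of points is stable under $\mathrm{Gal}(\Qp/\OO[1/p])$. Hence $\TT_\fm/\mathfrak j_k$ is free of rank $n(k)$ over $\OO$.

If $t\in\mathfrak j_k$, then $tt_0$ vanishes at every distinguished point of weight at most $k$. By semi-simplicity, $tL'$ kills $\cA_k^H$. By Lemma~\ref{approx}, $\ord(t\nu)\ge ck$. Applying Theorem~\ref{zero} to the image of $\mathfrak j_k$ in $\TT_\fm/p$, we get $n(k)\gg k^{e(X)}$.

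Since $\mathfrak p\TT_\fm\subset\mathfrak j_k$ for all $k$, we also get $\mathfrak p\nu=0$. By \eqref{nil}, $\ord(t\nu)\ge k$ for all $t\in\fm^{mk}$. So Theorem~\ref{zero} gives
$$\dim_\FF\TT/(p,\mathfrak p,\fm^{mk})\gg k^{e(X)}.$$
Thus $\TT/(p,\mathfrak p)$ has Krull dimension at least $e(X)$. Finally, $\TT/\mathfrak a$ has no $p$-torsion, so $p\notin\mathfrak p$. This proves the theorem.
\end{proof}

\section{Application to positive proportions}\label{appsec}

\begin{cor}\label{proportion}
Suppose we are in Setup~\ref{basic} and $e(X)=d$. Then the number of distinguished representations of level $U$ and weight at most $k$ has exact order $k^d$. They form a positive proportion of all the automorphic representations of level $U$ and weight at most $k$. This remains true if we only count those whose highest weight is regular.
\end{cor}
\begin{proof}
Combine Theorem~\ref{thma} with \eqref{count}. The weights on the walls of the dominant chamber contribute $O(k^{d-1})$ to the sum in \eqref{count}.
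\end{proof}

This covers the last four rows of the table in \S\ref{tablesec}. Whenever a non-zero period is known to force a non-zero $L$-value, it gives a non-vanishing theorem. We spell out one case. Let $F\neq\QQ$ be totally real. Let $V_n$ be a totally positive definite hermitian space of dimension $n$ over a CM extension of $F$, and let $V_{n+1}$ be the orthogonal sum of $V_n$ and a line spanned by a vector of norm $1$.

\begin{cor}
For a positive proportion of the automorphic representations of $\Un(V_n)\times\Un(V_{n+1})$ of any fixed level and weight at most $k$, the base change $\Pi_n\boxtimes\Pi_{n+1}$ is generic and $L(\frac12,\Pi_n\times\Pi_{n+1})\neq0$.
\end{cor}
\begin{proof}
By Corollary~\ref{proportion}, it suffices to treat a representation of regular highest weight which is distinguished by the diagonal $\Un(V_n)$. Let $i\in\{n,n+1\}$. The entries of the infinitesimal character of $\Pi_i$ differ by at least $2$. So by \cite[Corollaire 5.3]{La} and \cite{MW}, $\Pi_i$ is an isobaric sum of distinct conjugate self-dual cuspidal representations.

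By \cite{Fl}, each summand is distinguished by the general linear group over $F$, with respect to either the trivial character or the quadratic character $\eta$ of the CM extension. At a complex place, the summand is induced from distinct characters $(z/\bar z)^a$ with $a\in\frac{i-1}2+\ZZ$. So by \cite{Ke}, the character must be $\eta^{i+1}$. Thus $\Pi_n\boxtimes\Pi_{n+1}$ is a Hermitian Arthur parameter in the sense of \cite[\S1.1]{BCZ}. For such parameters, the main theorem of \cite{BCZ} says that a non-zero period forces a non-zero central value.
\end{proof}

\end{document}
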